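# The André–Pink–Zannier and Mordell–Lang conjectures for all Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the generalised André–Pink–Zannier conjecture for every Shimura variety. It was previously known in abelian type. The Mordell–Lang conjecture of Aslanyan and Daw follows. Along the way we extend Faltings' theorems on finiteness of isogeny classes and on semisimplicity to all Shimura varieties.

## 1. Introduction

Let $(G,X)$ be a Shimura datum and let $x\in X$ have Mumford–Tate group $M$. The *generalised Hecke orbit* of $x$ consists of the points $[\phi\circ x,g]\in \mathrm{Sh}_K(G,X)$, where $g\in G(\mathbb A_f)$ and $\phi:M\to G$ is a $\mathbb Q$-homomorphism with $\phi\circ x\in X$. The generalised André–Pink–Zannier conjecture says that the Zariski closure of any subset of such an orbit is a finite union of weakly special subvarieties.

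Aslanyan and Daw [AD] formulated a Mordell–Lang conjecture for Shimura varieties. They showed that it is the conjunction of André–Pink–Zannier and André–Oort. The latter is now a theorem [PST].

**Previous results.** When $x$ is special, André–Pink–Zannier follows from André–Oort. Pink [Pi] treated Galois generic points, Habegger and Pila [HP1] products of modular curves, and Orr [O1] curves in $\mathcal A_g$.

The best result is due to Richard and Yafaev [RY1, RY2]. They prove the conjecture in abelian type, and in general assuming a "uniform integral Tate conjecture". The recent mixed and hybrid extensions [RY3, Ri] also concern abelian type. For groups of type $E_6$ and $E_7$, and for some of type $D$, there are no abelian varieties to which Faltings' theorems could be applied.

**Results.** A point $[x,g]$ determines, up to isomorphism, a rational Hodge structure on $\operatorname{Lie}G^{\rm ad}$. Call two points *isogenous* if these Hodge structures are isomorphic. The isomorphism need not respect the Lie bracket. A generalised Hecke orbit lies in finitely many isogeny classes (Lemma 2.1).

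**Theorem A.** *In any Shimura variety, let $\Sigma$ be a subset of a finite union of isogeny classes. Then every irreducible component of the Zariski closure of $\Sigma$ is weakly special. In particular, the generalised André–Pink–Zannier conjecture is true.*

Together with [PST] and [AD, Theorems 3.10 and 4.3], this gives the following, in the terminology of [AD].

**Corollary (Mordell–Lang).** *Let $\Sigma$ be a structure of finite rank in any Shimura variety. Every subvariety contains only finitely many maximal $\Sigma$-special subvarieties, and only finitely many maximal $\Sigma$-atypical subvarieties.*

**Theorem B.** *Let $F\subset\mathbb C$ be finitely generated over the reflex field, and let $d\ge1$. An isogeny class in $\mathrm{Sh}_K(G,X)$ contains only finitely many points of degree at most $d$ over $F$.*

Finiteness of this kind was proposed by Ullmo and Yafaev [UY] as a generalised Shafarevich conjecture.

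**Theorem C.** *Let $G$ be adjoint, let $x\in X$, and let $p$ be a prime. Let $H\subset M_{\mathbb Q_p}$ be the identity component of the Zariski closure of the image of the $p$-adic Galois representation attached to $x$ (§2.1). Then $H$ is reductive, and the centralisers of $H$ and of $M_{\mathbb Q_p}$ in $G_{\mathbb Q_p}$ have the same identity component.*

**Method.** In §4 we bound the height of the rational points in an isogeny class. This is Faltings' argument [Fa], in the form given for motives by Kato [Ka] and Koshikawa [Ko], with relative $p$-adic Hodge theory used as in [PST]. Two new ingredients are needed.

1. The mod $p$ representations must have wild ramification bounded independently of $p$. This is needed even at the bad primes of the Shimura variety, where no good integral model is known. In §3 we show that such a bound propagates from one point of a curve to any other, and we start from a special point.
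2. In §5 we show that qualitative finiteness already produces many Galois conjugates of a point that are related to it by small Hecke correspondences. This replaces the Tate hypothesis and the polynomial Galois bounds of [RY2] in the Pila–Zannier method.

The proof is not effective, and it does not establish the uniform integral Tate conjecture.

## 2. Set-up and quoted results

We write $G_F$ for the absolute Galois group of a field $F$, and $\chi_{\rm cyc}$ for the cyclotomic character.

### 2.1. Isogeny classes

**Lemma 2.1.** *A generalised Hecke orbit lies in finitely many isogeny classes.*

*Proof.* The representations $\mathrm{Ad}\circ\phi$ of $M$ have fixed dimension. On them, the Hodge cocharacter of $x$ has weights in $\{-1,0,1\}$, and so do its conjugates under $M(\mathbb C)$ and $\mathrm{Aut}(\mathbb C)$. These conjugates generate $M$, so those in a maximal torus span its rational cocharacter space. Hence only finitely many representations occur up to isomorphism over $\mathbb C$, and therefore over $\mathbb Q$. ∎

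Theorems A and B are unaffected by change of level, Hecke translation and passage to $G^{\rm ad}$. So **from now on $G$ is adjoint**.

Put $V=\operatorname{Lie}G$ and $n=\dim V$, and regard $G$ as a subgroup of $\mathrm{GL}(V)$. Fix a lattice $\Lambda_0\subset V$, compatible with the decomposition into $\mathbb Q$-simple factors. Let $K=\prod K_p$ be the group of $g\in G(\mathbb A_f)$ that stabilise $\widehat\Lambda_0=\Lambda_0\otimes\widehat{\mathbb Z}$ and act trivially on $\Lambda_0/3\Lambda_0$. Eigenvalues of elements of $K_3$ lie in the torsion-free group $1+3\overline{\mathbb Z}_3$, so $K$ is neat.

We work on the neutral component $S=\Gamma\backslash X^+$, with uniformisation $\pi:X^+\to S$.

Fix $x\in X^+$, with Mumford–Tate datum $(M,X_M)$. Put $s=\pi(x)$ and $K_M=K\cap M(\mathbb A_f)$. The centre of $M$ is compact over $\mathbb R$, so $\mathrm{Sh}(M,X_M)\to\mathrm{Sh}_{K_M}(M,X_M)$ is a $K_M$-torsor.

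Let $F\subset\mathbb C$ be a finitely generated extension of the reflex field of $(M,X_M)$ over which $S$ and the point $[x,1]\in\mathrm{Sh}_{K_M}(M,X_M)$ are defined. If $s$ is algebraic, we take $F$ to be a number field. The formula $\sigma[x,1]=[x,\rho(\sigma)]$ at infinite level defines
$$\rho=(\rho_p)_p:G_F\to K_M .$$
Let $U$ be the image of $\rho$ and $U_p$ that of $\rho_p$. Write $V_p$ for the Galois module $V\otimes\mathbb Q_p$.

Let $\mathcal G$ be the set of $\gamma\in\mathrm{GL}(V)(\mathbb Q)$ with $\gamma x\gamma^{-1}\in X^+$. For $\gamma\in\mathcal G$ put
$$s_\gamma=\pi(\gamma x\gamma^{-1}),\qquad \Lambda_\gamma=\gamma^{-1}\Lambda_0,\qquad \phi_\gamma(m)=\gamma m\gamma^{-1}.$$
The points $s_\gamma$ form the isogeny class of $s$ in $S$. The group $\gamma M\gamma^{-1}$ is the Mumford–Tate group of a point of $X^+$, so $\phi_\gamma$ is a morphism of Shimura data $(M,X_M)\to(G,X)$. Functoriality of canonical models gives
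$$\sigma s_\gamma=[\gamma x\gamma^{-1},\phi_\gamma(\rho(\sigma))].\tag{1}$$

**Lemma 2.2** (compare [RY1])**.** *We have $\sigma s_\gamma=s_\gamma$ if and only if $\rho(\sigma)$ stabilises $\widehat\Lambda_\gamma$ and acts trivially on $\Lambda_\gamma/3\Lambda_\gamma$.*

*Proof.* The condition says that $u=\phi_\gamma(\rho(\sigma))$ lies in $K$. It is sufficient by (1).

Conversely, suppose $\sigma s_\gamma=s_\gamma$. Then $zu=k\in K$ for some $z\in G(\mathbb Q)$ fixing $\gamma x\gamma^{-1}$. Such a $z$ centralises $\phi_\gamma(M)$, so $z,u,k$ commute. The powers of $z$ are thus bounded in $G(\mathbb A_f)$ and in $G(\mathbb R)$, so $z$ has finite order. Its eigenvalues lie in $1+3\overline{\mathbb Z}_3$, since those of $u_3$ and $k_3$ do. Hence $z=1$. ∎

### 2.2. Quoted results

Let $\mathbb V_p$ be the $\mathbb Z_p$-local system on $S$ defined by $\Lambda_0$. Let $\overline S$ be a smooth projective toroidal compactification. Let $\mathcal V$ be the filtered flat bundle attached to $V$, canonically extended to $\overline S$. Its graded pieces lie in degrees $-1,0,1$. Our convention is that $\mathbb Q_p(-1)$ has its filtration jump in degree $1$.

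**(Q1) Automorphic bundles** [Mi, II.4–5, III.4–6]. For a Shimura subdatum of $(G,X)$, at neat level, a representation of its group defines a filtered flat bundle on the canonical model. Under every complex embedding of the reflex field, this bundle underlies a polarisable real variation of Hodge structure. These constructions are functorial in the representation, the level and the Shimura datum.

The real structure at a conjugate embedding is constructed using an auxiliary special point. For $\mathcal V$ it does not depend on that point. Indeed, two flat real structures compatible with the bracket differ by a Lie algebra automorphism commuting with the monodromy group, which is Zariski dense.

**(Q2) $p$-adic comparison** [LZ], [DLLZ, Theorem 1.5 and §5]. The corresponding $p$-adic local systems are de Rham. The functor $D_{\rm dR}$, which commutes with passage to fibres, takes them to the bundles of (Q1), with the same functoriality.

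Moreover, on the pro-Kummer-étale site of $\overline S$, the sheaf $\mathbb V_p\otimes\widehat{\mathcal O}$ has a Hodge–Tate filtration with graded pieces $\operatorname{gr}^i\mathcal V\otimes\widehat{\mathcal O}(-i)$. At classical points of $S$ it is the one given by the Hodge–Tate decomposition [BP, §4.4.38].

**(Q3) Large primes.** For every sufficiently large number field $F$, there are an integer $N$, divisible by $3\operatorname{disc}F$, and a smooth model $\mathcal S$ over $\mathcal O_F[1/N]$ with geometrically connected fibres, such that:

* (a) For every $p$, $\mathbb V_p$ extends to $\mathcal S[1/p]$.
* (b) For $v\nmid N$, a point of $S(F_v)$ at which $\mathbb V_3$ is unramified lies in $\mathcal S(\mathcal O_v)$.
* (c) For $v\mid p$ with $p\nmid N$, $\mathbb V_p$ comes, up to Tate twist, from a Fontaine–Laffaille module on the $v$-adic completion of $\mathcal S$. This module is a filtered lattice in $\mathcal V$. Its fibre at a point of $\mathcal S(\mathcal O_v)$ is the Fontaine–Laffaille module of the fibre of $\mathbb V_p$.

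See [BST, Theorem 1.3 and §5]. Part (a) rests on [KP]. Part (c) rests on [PST], including its §2 and the appendix by Esnault and Groechenig; for abelian type see also [Lo]. When $s$ is algebraic, we enlarge $N$ so that $s\in\mathcal S(\mathcal O_F[1/N])$.

**(Q4) Frobenius eigenvalues.** Let $s$ be algebraic and $F$ sufficiently large. For almost every place $w$, there is a nonzero polynomial $Q_w\in\mathbb Q[t]$ whose complex roots all have absolute value $1$, and which vanishes on the eigenvalues of $\rho_p(\mathrm{Frob}_w)$ for every $p$ with $w\nmid p$.

This is checked on $\mathbb Q$-simple factors. In real rank at least $2$, independence of $p$ is [KP, Theorem 1.3]. Purity then follows from [La, De], because the monodromy on the special fibre is Zariski dense in a semisimple group [KP, §2]. A factor of real rank $1$ is of abelian type. For such a factor, $V_p$ is a subquotient of the endomorphisms of the Tate module of an abelian variety, and Weil's theorem applies.

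**(Q5) Fontaine–Laffaille theory** [FL]. Work over an absolutely unramified $p$-adic field with perfect residue field. Say that a finite Galois module has *amplitude $\le a$* if it is a subquotient of a lattice in a crystalline representation with weights in $[-a,a]$. This property passes to subquotients and Pontryagin duals, and amplitudes add under tensor products.

If $2a\le p-2$, there is an exact fully faithful functor $D$ from such modules to Fontaine–Laffaille modules. It has the following properties.

* Each functor $\operatorname{gr}^iD$ is exact, and $D$ takes stable lattices to lattices in $D_{\rm dR}$.
* On a simple inertia module $W$ of dimension $f$, inertia acts through $\theta_f^{\,a_0+a_1p+\dots+a_{f-1}p^{f-1}}$. Here $\theta_f$ is a fundamental character of level $f$, and the $-a_j$ are the filtration jumps of $D(W)$.
* If $\operatorname{gr}^iD(W)=0$ for all $i\neq0$, then $W$ is unramified.

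## 3. Wild ramification at bad primes

Let $k$ be a complete discretely valued field of characteristic $0$, with algebraically closed residue field of characteristic $q>0$. Let $\varpi$ be a uniformiser and $\mathbf C$ a completed algebraic closure.

A finite étale cover $Y$ of a disc *splits* if, over $\mathbf C$, it is a disjoint union of copies of the disc. In that case, Taylor expansion at a rational point $z$ identifies $Y$ with the product of the disc and the fibre $Y_z$.

By Mal'cev's theorem, there is a constant $J=J(n)$ such that every solvable subgroup of $\mathrm{GL}_n$ over an algebraically closed field has a triangularisable normal subgroup of index at most $J$.

Covers of bounded degree split over discs of a uniform radius [DwR]. We need this for covers of unbounded degree. The first lemma is in the spirit of Miki's theorem [Mk], and the second uses Dwork's transfer principle.

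**Lemma 3.1.** *There is $r_0=r_0(k,J)\in|k^\times|$ such that, if $[k':k]\le J$, every torsor under a finite abelian group on the closed unit disc over $k'$ splits over $|t|\le r_0$.*

*Proof.* We may assume the group is cyclic of prime power order. Over $\mathbf C$, the torsor is obtained by extracting a root of a unit $f\in1+t\,\mathfrak m_{\mathbf C}\langle t\rangle$. If the order is prime to $q$, this root exists on the whole disc.

Suppose the order is $q^m$. The class of the torsor is invariant under $G_{k'}$. By Kummer theory, every coefficient $a\in\mathcal O_{\mathbf C}$ of $f'/f$ is therefore invariant modulo $q^m$ under the twisted action $\sigma*a=\chi_{\rm cyc}(\sigma)^{-1}\sigma(a)$ of $G_{k'}$.

By Tate [Ta, §3.3], $H^0(G_k,\mathbf C(-1))=H^1(G_k,\mathbf C(-1))=0$. So the coboundary map from $\mathbf C(-1)$ to the Banach space of continuous cocycles is bijective. The open mapping theorem gives a constant $c_0$ with
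$$|b|\le c_0\sup_{\sigma\in G_k}|\sigma*b-b|\qquad(b\in\mathbf C).$$
Apply this to $b=\sum_{\sigma\in G_k/G_{k'}}\sigma(e)\,(\sigma*a)$, where $e$ runs over an $\mathcal O_k$-basis of $\mathcal O_{k'}$. These elements are $G_k$-invariant modulo $q^m$. Cramer's rule gives
$$|a|\le c_0|q|^m|\operatorname{disc}(k'/k)|^{-1/2}.$$
The valuation of the discriminant is bounded in terms of $k$ and $J$. Hence $q^{-m}f'/f\in q^{-c}\mathcal O_{\mathbf C}\langle t\rangle$ for an integer $c=c(k,J)\geq 0$. It follows that $f^{1/q^m}=\exp\bigl(q^{-m}\int_0^t f'/f\bigr)$ converges on $|t|\le|q|^{c+2}$. ∎

**Lemma 3.2.** *There is $r=r(k,n)>0$ such that, for every prime $p\ne q$, every $\mathrm{GL}_n(\mathbb F_p)$-torsor $Y$ on the closed unit disc over $k$ splits over $|t|\le r$.*

*Proof.* Let $B$ be the integral closure of $R=\mathcal O_k\langle t\rangle$ in $\mathcal O(Y)$. Let $I\subset \mathrm{GL}_n(\mathbb F_p)$ be the inertia group of a prime $\mathfrak Q$ of $B$ above $\varpi R$. Its commutator subgroup is a $q$-group, so $I$ is solvable. Let $A\subset I$ be a normal subgroup of index at most $J$ that is triangularisable over $\overline{\mathbb F}_p$. Then $[A,A]$ is both a $p$-group and a $q$-group, so $A$ is abelian.

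The ring $B^I$ is étale over $R$ at $\mathfrak Q\cap B^I$, hence on a neighbourhood of that prime. So for $z\in\mathcal O_k$ outside finitely many residue classes, $Y/I$ has a section over the residue disc of $z$. Over $|t-z|\le|\varpi|$, the structure group of $Y$ thus reduces to $I$.

Choose a subnormal series from $I$ to $A$ with abelian quotients, of length at most $J$. Apply Lemma 3.1 to each quotient in turn, and finally to $A$. At each step we shrink the disc and pass to a field over which the resulting constant torsor has a point. The total degree of these field extensions is at most $[I:A]\le J$. We conclude that $Y$ splits over $|t-z|\le r_1$, where $r_1=|\varpi|r_0^{J+1}$.

It remains to move from these points $z$ to $0$. For $y\in B$ put $y_i=\frac1{i!}(d/dt)^iy\in\mathcal O(Y)$. Cauchy's inequality gives $|y_i|\le r_1^{-i}$ at all points above such a $z$. For each $i$, we can choose $z$ so that all coefficients of the characteristic polynomial of $y_i$ over $k\langle t\rangle$ attain their supremum norms at $z$. Hence $|y_i|\le r_1^{-i}$ on all of $Y$. Taylor expansion at each point above $0$ now gives a section over $|t|<r_1$. Any $r<r_1$ works. ∎

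For a finite étale $k$-scheme $E$, let $\delta(E)$ be the valuation of the discriminant of its maximal order, divided by its degree.

**Proposition 3.3.** *Let $C$ be a smooth geometrically connected curve over $k$, and let $a,b\in C(k)$. There is a constant $c=c(C,a,b,n)$ such that*
$$\delta(Y_b)\le\delta(Y_a)+c$$
*for every prime $p\neq q$ and every $\mathrm{GL}_n(\mathbb F_p)$-torsor $Y\to C$.*

*Proof.* By Lemma 3.2, all such torsors split over one fixed disc around $a$. Take a regular proper model of the compactification $\overline C$ and repeatedly blow up the specialisation of $a$. We obtain a regular model $\mathcal C$, independent of $Y$, with special fibre $\mathcal C_0=\sum m_jD_j$, in which a component $D_0$ of multiplicity one corresponds to the Gauss point of such a disc.

Let $d$ be the degree of $Y\to C$. The normalisation $\mathcal Y$ of $\mathcal C$ in $Y$ is finite and flat over $\mathcal C$. Write its discriminant divisor as $\Delta=\Delta_h+\Delta_v$, with $\Delta_h$ horizontal and $\Delta_v$ vertical. Since $k$ has characteristic $0$, $\Delta_h$ is at most $d$ times the closure of $\overline C\setminus C$. By the choice of $D_0$, its coefficient in $\Delta_v$ is $d\,\delta(Y_a)$.

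Let $\widetilde{\mathcal Y}$ be the minimal desingularisation of $\mathcal Y$, with its map $g$ to $\mathcal C$. Write $\omega$ for relative canonical divisors over $\mathcal O_k$. Every vertical prime divisor $E$ on $\widetilde{\mathcal Y}$ satisfies
$$\omega_{\widetilde{\mathcal Y}}\cdot E=2p_a(E)-2-E^2\ge-2.$$
If $E$ is contracted in $\mathcal Y$, minimality gives $\omega_{\widetilde{\mathcal Y}}\cdot E\ge0$. The multiplicities in $g^*D_j$ of the non-contracted components sum to at most $d$. Therefore
$$\omega_{\widetilde{\mathcal Y}}\cdot g^*D_j\ge-2d.$$

On the other hand, $\omega_{\widetilde{\mathcal Y}}=g^*\omega_{\mathcal C}+\mathcal R$, where $\mathcal R$ is the different away from the contracted curves. Thus $g_*\mathcal R=\Delta$, and the projection formula gives
$$d\,\omega_{\mathcal C}\cdot D_j+\Delta\cdot D_j\ge-2d .$$

It follows that $\Delta_v\cdot D_j\ge-O(d)$ for every $j$, with constants independent of $Y$. Since $\sum_j m_j\Delta_v\cdot D_j=0$, we get $|\Delta_v\cdot D_j|=O(d)$. The intersection form on vertical divisors has kernel $\mathbb Q\,\mathcal C_0$. Looking at the coefficient of $D_0$, we obtain
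$$\Delta_v=d\,\delta(Y_a)\,\mathcal C_0+O(d).$$

Now intersect $\Delta$ with the section defined by $b$. The discriminant of $b^*\mathcal Y$ has valuation $d\,\delta(Y_a)+O(d)$. Since $b^*\mathcal Y$ is the spectrum of an order in $\mathcal O(Y_b)$, this valuation is at least $d\,\delta(Y_b)$. ∎

**Proposition 3.4.** *Let $s$ be algebraic. After replacing $F$ by a finite extension, $\rho_p(I_w)$ is a pro-$p$ group for every prime $p$ and every inertia group $I_w$ with $w\nmid p$. It is trivial if $w\nmid Np$.*

*Proof.* The last assertion is (Q3)(a). Choose a special point $a\in S$, with Mumford–Tate torus $T$. Enlarge $F$ so that there is a smooth geometrically connected curve $C\to S$ with rational points above $a$ and $s$. Fix $w\mid N$, of residue characteristic $q$.

By the reciprocity law, the Galois representation at $a$ sends $z\in\mathcal O_w^\times$ to the product of its reflex norm, which lies in $T(\mathbb Q_q)$, and an element of $T(\mathbb Q)$. For $z$ close to $1$, this last element lies in $T(\mathbb Q)\cap K=\{1\}$. So one open subgroup of $I_w$ acts trivially on $\mathbb V_{p,a}$ for all $p\ne q$.

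Apply Proposition 3.3 over the completed maximal unramified extension of $F_w$, to the torsors of bases of $\mathbb V_p/p$. It shows that the extension of $F_w$ cut out by $\bar\rho_p=\rho_p\bmod p$ has normalised discriminant valuation bounded independently of $p\ne q$.

Finite quotients of $G_{F_w}$ are solvable, and $F_w$ has only finitely many extensions of degree at most $J$. So all the $\bar\rho_p$ become triangularisable over one finite extension $k_1$ of $F_w$. A diagonal character $\chi$ cuts out a cyclic extension of $k_1$, again with bounded normalised discriminant valuation. At least half of the powers of $\chi$ have the same conductor as $\chi$. By the conductor–discriminant formula, the conductor of $\chi$ is bounded.

By local class field theory, all these characters become unramified over one finite extension $k_2$ of $k_1$. Over $k_2$, inertia acts unipotently modulo $p$, hence through a pro-$p$ group. Finally, choose a finite Galois extension of $F$ whose completions contain these fields $k_2$, for the finitely many $w\mid N$. ∎

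## 4. Rational points in an isogeny class

In this section $s$ is algebraic, and $F$ is a number field large enough for (Q3), (Q4) and Proposition 3.4. Absolute values on $F_v$ extend the standard ones on $\mathbb Q$, and $n_v$ denotes the local degree.

For a subquotient $W$ of $V_p$, put
$$t_v(W)=\sum_i i\dim\operatorname{gr}^iD_{\rm dR}(W|_{G_{F_v}}),\qquad t(W)=\sum_{v\mid p}n_vt_v(W).$$
For large $p$, and $W$ a quotient of two stable lattices that is killed by $p$, define $t_v(W)$ and $t(W)$ in the same way using the functor $D$ of (Q5).

**Lemma 4.1.** *(i) For every $p$ and every $G_F$-subquotient $W$ of $V_p$, we have $t(W)=0$.*

*(ii) There is $p_0$ such that $t(\Lambda/\Lambda')=0$ for all $p\ge p_0$ and all $G_F$-stable lattices $p\Lambda\subset\Lambda'\subset\Lambda$ in $V_p$.*

*Proof.* Let $W$ be the module in question and put $t=t(W)$. Let $\psi$ be the character of $G_{\mathbb Q}$ obtained by restricting the idele class character $\det W$ to the ideles of $\mathbb Q$.

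Choose a prime $\ell\nmid Np$ such that (Q4) applies to every $w\mid\ell$. In (ii) we fix one $\ell$ for all large $p$. Let $R\in\mathbb Z[X]$ be a nonzero polynomial whose roots are the products of at most $n[F:\mathbb Q]$ roots of $\prod_{w\mid\ell}Q_w$, with repetition allowed. Its complex roots have absolute value $1$. It vanishes at
$$\psi(\mathrm{Frob}_\ell)=\prod_{w\mid \ell}\det(\mathrm{Frob}_w\mid W).$$

(i) At $v\mid p$, the character $\det W\cdot\chi_{\rm cyc}^{t_v(W)}$ has Hodge–Tate weight zero, so it is finite on inertia. Hence $\psi\chi_{\rm cyc}^t$ is finite on every inertia group and unramified almost everywhere. It therefore has finite order. Evaluating at $\mathrm{Frob}_\ell$ shows that $\ell^{t}$ has absolute value $1$, so $t=0$.

(ii) By (Q5), $\det W=\bar\chi_{\rm cyc}^{-t_v(W)}$ on $I_v$ for $v\mid p$. By Proposition 3.4, $\det W$ is unramified at all other finite places. So $\psi\bar\chi_{\rm cyc}^t$ is unramified at every prime, and hence trivial. Thus $R(\ell^{-t})\equiv0\pmod p$. We have $|t|\le n[F:\mathbb Q]$, and $R(\ell^{-t})\neq0$ if $t\ne0$. So $t=0$ for all large $p$. ∎

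Following Kato, put
$$L=\det\operatorname{gr}^1\mathcal V\otimes(\det\operatorname{gr}^{-1}\mathcal V)^{-1},$$
and fix $0\neq e\in L_s$. Let $v\mid p$. A lattice $\Lambda\subset V_p$ defines a norm on $V_p\otimes\mathbb C_p$. This induces subquotient norms on the graded pieces of the Hodge–Tate filtration, and hence a norm $\|\cdot\|_{\Lambda,v}$ on $L_s\otimes F_v$.

**Lemma 4.2.** *For fixed $p$, the function $\beta(\Lambda)=\sum_{v\mid p}n_v\log\|e\|_{\Lambda,v}$ is bounded on the set of $G_F$-stable lattices in $V_p$.*

*Proof.* Let $A=\mathbb Q_p[U_p]\subset\operatorname{End}V_p$. Each element of $A\otimes\mathbb C_p$ has a nonzero multiple in $\mathcal O_{\mathbb C_p}[U_p]$. So its operator norm is bounded uniformly over all stable lattices. We use this to make three modifications, each of which changes $\beta$ by a bounded amount.

First, the Hodge–Tate projectors $\epsilon_v^i$ lie in $A\otimes\mathbb C_p$, by Sen's theorem [Se]. So we may replace the subquotient norms by the subspace norms on the images of the $\epsilon^i_v$.

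Second, write $A=B\oplus\operatorname{rad}A$ with $B$ a semisimple subalgebra. Let $\eta_v^i\in B\otimes\mathbb C_p$ be the projection of $\epsilon_v^i$. The unit $\sum_i\eta_v^i\epsilon_v^i$ of $A\otimes\mathbb C_p$ conjugates $\epsilon_v^i$ to $\eta_v^i$. Transporting $e$ by this unit, we may replace $\epsilon_v^i$ by $\eta_v^i$.

Third, fix a maximal order $\mathcal O\subset B$ and replace $\Lambda$ by $\mathcal O\Lambda$.

We claim that the resulting function on $\mathcal O$-stable lattices is constant. Any two such lattices differ by an element $z\in\operatorname{Aut}_B(V_p)$ [Re, Theorem 18.10]. Up to sign, the difference of the two values is
$$\sum_{v\mid p}n_v\sum_i i\,\log\bigl|\det\bigl(z\mid\eta_v^i(V_p\otimes\mathbb C_p)\bigr)\bigr| .$$
This is a continuous homomorphism $\operatorname{Aut}_B(V_p)\to\mathbb R$. The group is a product of general linear groups over $p$-adic division algebras. So the homomorphism is determined by its values on the elements that act by $p$ on one $B$-isotypic component and trivially on the others. Such a value is a multiple of $t(W)$, where $W$ is the corresponding Jordan–Hölder factor of $V_p$. It vanishes by Lemma 4.1(i). ∎

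**Proposition 4.3.** *The isogeny class of an algebraic point contains only finitely many points rational over any given number field.*

*Proof.* We may take the number field to be $F$.

*The height.* The bundle $L$ is the square of the logarithmic canonical bundle of $\overline S$. So a power of $L$ is the pullback of an ample bundle on the Baily–Borel compactification [Mu].

At finite places, give $L$ the norms $\|\cdot\|_v$ of a proper model of $(\overline S,L)$. After enlarging $N$, this model contains $\mathcal S$ as an open subscheme. At infinite places use the Hodge norm. It satisfies $\|a\otimes\bar a^{-1}\|=1$ for $0\neq a\in\det\operatorname{gr}^1$, so it depends only on the real Hodge structure and not on a polarisation. It has logarithmic singularities along the boundary [Mu].

By Faltings' lemma on such metrics [Fa], the height
$$h(s')=-\sum_vn_v\log\|e'\|_v\qquad(0\ne e'\in L_{s'})$$
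is bounded above only on finite subsets of $S(F)$. It suffices to bound $h(s_\gamma)$ for $s_\gamma\in S(F)$.

*Comparison with $s$.* Let $s_\gamma\in S(F)$. By Lemma 2.2, $U\subset K'=K_M\cap\phi_\gamma^{-1}(K)$. So $[x,1]$ is an $F$-point of $\mathrm{Sh}_{K'}(M,X_M)$. The inclusion of $M$ maps it to $s$, and $\phi_\gamma$ maps it to $s_\gamma$.

The map $\gamma$ is an isomorphism of $M$-representations $V\to\phi_\gamma^*V$. By (Q1), it gives a filtered $F$-isomorphism $\gamma_{\rm dR}:\mathcal V_s\to\mathcal V_{s_\gamma}$ that respects the real structures at all infinite places. By (Q2), $\gamma_{\rm dR}$ corresponds at $v\mid p$ to an isomorphism of Galois representations under which $\mathbb V_{p,s_\gamma}$ pulls back to $\Lambda_{\gamma,p}=\Lambda_\gamma\otimes\mathbb Z_p$.

The infinite places therefore contribute nothing to the difference of heights, and
$$h(s)-h(s_\gamma)=\sum_p\Delta_p,\qquad \Delta_p=\sum_{v\mid p}n_v\log\frac{\|\gamma_{\rm dR}e\|_v}{\|e\|_v}.$$

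*Each $\Delta_p$ is bounded independently of $\gamma$.* Fix $v\mid p$. The proper space $\overline S_{\mathbb C_p}$ is covered by finitely many affinoid perfectoid objects of its pro-Kummer-étale site on which $\mathbb V_p$ and the $\operatorname{gr}^i\mathcal V$ are trivial and the filtration of (Q2) splits. On each of them, the resulting isomorphism
$$\mathbb V_p\otimes\widehat{\mathcal O}\cong\bigoplus_i\operatorname{gr}^i\mathcal V\otimes\widehat{\mathcal O}(-i)$$
and its inverse are matrices of bounded functions. So the norm on $L$ defined by $\mathbb V_p$ is equivalent to the model norm, uniformly on $S(F_v)$. Hence
$$\Delta_p=\beta(\Lambda_{\gamma,p})-\beta(\Lambda_{0,p})+O(1),$$
which is bounded by Lemma 4.2.

*For $p$ large, independently of $\gamma$, we have $\Delta_p=0$.* Take $p\ge p_0$ with $p\nmid N$, and $v\mid p$. By (Q3)(b), $s_\gamma$ lies in $\mathcal S(\mathcal O_v)$, since $s$ does.

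The module in (Q3)(c) defines a second integral structure on $L$ over the completion of $\mathcal S$. The special fibre is smooth and connected, so the two integral structures differ by a constant power of $p$. That constant cancels in $\Delta_p$. We may therefore compute $\Delta_p$ with the lattices $D(\Lambda_{\gamma,p})$ and $D(\Lambda_{0,p})$.

Any two stable lattices are joined by a chain of inclusions of stable lattices of the form $p\Lambda\subset\Lambda'\subset\Lambda$. By exactness of $\operatorname{gr}^iD$, such a step contributes $\pm t(\Lambda/\Lambda')\log p$. This is zero by Lemma 4.1(ii).

Thus $h(s_\gamma)$ is bounded. ∎

## 5. Nearby Galois conjugates

We now look for subgroups of $U$ that move $\Lambda_\gamma$ to many other lattices, all of them close to $\Lambda_\gamma$. The valuation $v_p$ is normalised by $v_p(p)=1$.

**Lemma 5.1.** *Let $u\in\mathrm{GL}(V_p)$ have all its eigenvalues $\lambda$ in the disc $v_p(\lambda-1)>1/(p-1)$. If $u^{p^j}$ stabilises a lattice $\Lambda$, where $j\ge1$, then $p^{2nj}u^a\in\operatorname{End}\Lambda$ for all $a\in\mathbb Z$.*

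*Proof.* Put $Y=(u^{p^j}-1)/p^j$. Its eigenvalues have valuation greater than $1/(p-1)$, and
$$u^a=\sum_{i\ge0}a(a-p^j)\cdots(a-(i-1)p^j)\,\frac{Y^i}{i!}.$$
Let $\xi=p^{1/(p-1)}$. The numbers $\xi^i/i!$ are integral, and so is the characteristic polynomial of $Y/\xi$. By Cayley–Hamilton, $u^a$ is an integral combination of the powers $(Y/\xi)^i$ with $i<n$. Finally, $Y/\xi$ has operator norm at most $p^{j+1}$ with respect to $\Lambda$. ∎

In the next two lemmas, $I$ is the inertia group of $\mathbb Q_p$ and $P$ is its wild inertia subgroup.

**Lemma 5.2.** *Let $E$ be a finite $\mathbb Z_p[I]$-module of amplitude $\le a$, where $4a\le p-2$. If $P$ acts trivially on $E$, then $I$ acts trivially on $pE$.*

*Proof.* The module $E$ is a direct sum of modules $W(\mathbb F_{p^f})/p^m$, with $I$ acting by the Teichmüller lift $[\bar\chi]$ of a character $\bar\chi$ whose values generate $\mathbb F_{p^f}$. We must show that $\bar\chi=1$ if $m\ge2$. Passing to a quotient, we may assume $m=2$.

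By (Q5), $\bar\chi=\theta_f^{\sum a_jp^j}$ with $|a_j|\le a$. So $\bar\chi$ lifts to the crystalline character $\chi=\prod_j(\mathrm{Fr}^j\circ\chi_{\rm LT})^{a_j}$, where $\chi_{\rm LT}:I\to W(\mathbb F_{p^f})^\times$ is the Lubin–Tate character.

The module given by $[\bar\chi]\chi^{-1}\bmod p^2$ has amplitude $\le2a$ and trivial Jordan–Hölder factors. By (Q5), its only filtration jump is $0$, so it is trivial. Thus $\chi\bmod p^2$ is trivial on $P$.

Since $\chi_{\rm LT}(P)=1+pW(\mathbb F_{p^f})$, we get $\sum_ja_jz^{p^j}=0$ for all $z\in\mathbb F_{p^f}$. So every $a_j$ is divisible by $p$, and hence zero. ∎

**Lemma 5.3.** *Let $p\geq 8n^2+2$. Let $\varrho$ be an $n$-dimensional crystalline representation of $I$ with weights in $[-1,1]$, and let $\Lambda$ be a lattice stable under $P$. Then:*

1. *$p^{n^2}\varrho(I)\subset\operatorname{End}\Lambda$;*
2. *either $I$ stabilises $\Lambda$, or the $I$-orbit of $\Lambda$ has at least $(p-1)/2$ elements.*

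*Proof.* (1) Put $A=\mathbb Z_p[\varrho(I)]$ and $A_P=\mathbb Z_p[\varrho(P)]$. Since $A_P\subset\operatorname{End}\Lambda$, it suffices to prove $p^{n^2}A\subset A_P$.

Choose a basis $e_1,\dots,e_m$ of $A$, where $m\le n^2$, such that
$$A_P=\bigoplus_i p^{d_i}\mathbb Z_pe_i,\qquad 0=d_1\le\dots\le d_m\le\infty .$$
Here $d_1=0$ because $1\notin pA$. If all consecutive $d_i$ differ by at most $1$, we are done. Suppose instead that $d_r<\infty$ and $d_{r+1}\ge d_r+2$ for some $r<m$.

Let $B$ be the image of $A\cap p^{-d_r}A_P$ in $A/p^2A$. It is the free direct summand with basis $e_1,\dots,e_r$. It contains $1$, and it is stable under left multiplication by $P$ and under conjugation by $I$.

Let $I$ act on $A$ by left multiplication. Then $\bigwedge^r(A/p^2A)$ has amplitude $\le n^2$. The group $P$ acts on the vector $w=e_1\wedge\dots\wedge e_r$ through the character $\psi(g)=\det(g\mid B)$. This character is invariant under conjugation by $I$, because $B$ is. So $P$ acts by the scalars $\psi$ on all of $E=\mathbb Z_p[I]w$.

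Consequently $P$ acts trivially on $\operatorname{End}E$, which has amplitude $\le2n^2$. Let $\epsilon\in\operatorname{End}E$ be the restriction of the coordinate projection onto the line spanned by $w$. By Lemma 5.2, $p\epsilon$ commutes with $I$. So for $g\in I$,
$$p\,gw=p\,\epsilon(gw)\in\mathbb Z\,pw .$$
This says that the line spanned by $w$ modulo $p$ is $I$-stable. Hence the image of $B$ in $A/pA$ is a left ideal. It contains $1$, which contradicts $r<m$.

(2) By Schur–Zassenhaus, $\varrho(I)=\varrho(P)\langle g\rangle$ with $g$ of finite order prime to $p$. By (Q5), the ratio of two tame characters of the reduction of $\varrho$ has the form $\theta_f^{\sum a_jp^j}$ with $|a_j|\le2$. Since $|\sum a_jp^j|\le 2(p^f-1)/(p-1)$, a nontrivial such ratio has order at least $(p-1)/2$.

Suppose the orbit of $\Lambda$ has size $b<(p-1)/2$. Then $g^b$ stabilises $\Lambda$, and distinct eigenvalues of $g$ have $b$-th powers that are distinct modulo $p$. By Lagrange interpolation, $g$ is a polynomial in $g^b$ with integral coefficients. So $g$ stabilises $\Lambda$. ∎

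**Proposition 5.4.** *Let $x\in X^+$ be arbitrary, and put $\kappa=2n^2$. For every $T_0$ there is a finite set $\Phi\subset S$ with the following property. If $\gamma\in\mathcal G$ and $s_\gamma\notin\Phi$, then there are an integer $T\ge T_0$ and a subgroup $\Theta\subset U$ such that*
$$T^\kappa\,\Theta\subset\operatorname{End}\widehat\Lambda_\gamma\qquad\text{and}\qquad \#\bigl(\Theta\cdot\widehat\Lambda_\gamma\bigr)\ge T/3.\tag{2}$$

*Proof.* We may replace $F$ by a finite extension, since this only shrinks $U$. In Steps 1–3 we assume that $s$ is algebraic.

*Step 1: the structure of $U$.* Serre's criterion [S1, Théorème 1] says that a family of representations of bounded dimension satisfying the conclusion of Proposition 3.4 becomes independent over a finite extension. So we may assume $U=\prod_pU_p$.

We next repeat an argument from [S1]. Let $U_p^\dagger\subset U_p$ be the closed normal subgroup generated by all pro-$p$ subgroups and all inertia groups above $p$. The quotient $U_p/U_p^\dagger$ is a subquotient of $\mathrm{GL}_n(\mathbb F_p)$ of order prime to $p$. By Jordan's theorem, in the form given in [S1], it has an abelian normal subgroup of index bounded in terms of $n$.

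By Proposition 3.4, the corresponding extension of $F$ is unramified at all finite places. Hermite's theorem and finiteness of narrow class groups leave only finitely many possibilities for this extension. These extensions are linearly disjoint as $p$ varies. Hence $U_p=U_p^\dagger$ for all large $p$.

Choose $p_1>\max(T_0,N,8n^2+2)$ such that this holds for all $p\ge p_1$. Suppose that no pair $(T,\Theta)$ with $T\geq T_0$ satisfies (2) for $\gamma$. Write $\Lambda=\Lambda_\gamma$.

*Step 2: for $p\ge p_1$, the group $U_p$ stabilises $\Lambda_p$.* Suppose an element $u$ of a pro-$p$ subgroup moves $\Lambda_p$. Replacing $u$ by a power, we may assume that $u^p$ stabilises $\Lambda_p$. The eigenvalues of $u$ satisfy $v_p(\lambda-1)\ge1/n>1/(p-1)$. By Lemma 5.1, the pair $(p,\langle u\rangle)$ satisfies (2), a contradiction.

So all pro-$p$ subgroups stabilise $\Lambda_p$, and in particular all wild inertia groups above $p$ do. If the image $\Theta\subset U_p$ of an inertia group above $p$ moved $\Lambda_p$, then $(p,\Theta)$ would satisfy (2), by (Q3)(c) and Lemma 5.3. Hence $U_p^\dagger=U_p$ stabilises $\Lambda_p$.

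*Step 3: small primes.* For $p<p_1$, choose $j\geq1$ with $p^j\ge T_0$. Let $u\in U_p$ act trivially on $\Lambda_0/p^2\Lambda_0$. If $u^{p^j}$ moved $\Lambda_p$, some power $u'$ of $u$ would give $\Lambda_p$ an orbit of size exactly $p^j$. Then $(p^j,\langle u'\rangle)$ would satisfy (2), by Lemma 5.1.

So $\Lambda_p$ is stable under the group generated by these elements $u^{p^j}$. That group is open in the $p$-adic Lie group $U_p$.

Thus $\widehat\Lambda$ is stable under an open subgroup $\prod U_p'$ of $U$ that does not depend on $\gamma$. There are only finitely many continuous homomorphisms $U_3'\to\mathrm{GL}_n(\mathbb F_3)$. Replacing $U_3'$ by the intersection of their kernels, we may assume it acts trivially on $\Lambda/3\Lambda$. By Lemma 2.2, $s_\gamma$ is rational over a number field independent of $\gamma$. By Proposition 4.3, it lies in a finite set.

*Step 4: transcendental points.* Let $k$ be the algebraic closure of $\mathbb Q$ in $F$. Spread the point $[x,1]$ out to a morphism $B\to\mathrm{Sh}_{K_M}(M,X_M)$, where $B$ is a smooth geometrically connected $k$-variety with function field $F$. The inclusion $F\subset\mathbb C$ is a point $\eta\in B(\mathbb C)$.

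In the pullback of $\mathrm{Sh}(M,X_M)$ to $B$, the connected component through $(\eta,[x,1])$ is a $U$-torsor. The Frattini subgroup of $U_3$ is open. So Hilbert irreducibility gives $b\in B(\overline{\mathbb Q})$ whose Galois group surjects onto $U_3$ [S2, §10.6].

Continue $x$ along a path from $\eta$ to $b$, obtaining $x_b\in M(\mathbb R)^+\cdot x$. Then $\pi(x_b)$ is algebraic, and its Galois image is a subgroup of $U$.

We claim that the Mumford–Tate group $M_b\subset M$ of $x_b$ equals $M$. The group $M_b(\mathbb Q_3)$ contains an open subgroup of $U_3$. So it contains a finite-index subgroup of the topological monodromy group of $B(\mathbb C)$. By the theorem of the fixed part, every Hodge tensor at $x_b$ is then Hodge at $x$. This proves the claim.

Consequently $x$ and $x_b$ define the same set $\mathcal G$. For either base point, $s_\gamma=s_{\gamma'}$ if and only if $\gamma'\in\Gamma\gamma\operatorname{Aut}_M(V)$. So the proposition for $x_b$ implies the proposition for $x$. ∎

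**Proof of Theorem B.** We may enlarge $F$ to a field as in §2.1. Take $T_0>3d$ in Proposition 5.4. By Lemma 2.2, every $s_\gamma\notin\Phi$ has more than $d$ conjugates over $F$. ∎

## 6. Proof of Theorem A

For a closed subvariety $Z\subset S$, let $Z^+$ be the Zariski closure of the union of the positive-dimensional weakly special subvarieties contained in $Z$.

**Proposition 6.1.** *Every isogeny class meets $Z\setminus Z^+$ in a finite set.*

*Proof.* Enlarge $F$ so that $Z$ and $Z^+$ are defined over it. Let $\mathcal F\subset X^+$ be a semialgebraic fundamental set that is a finite union of rational translates of a Siegel set. We use three standard results.

* The map $\pi|_{\mathcal F}$ is definable in $\mathbb R_{\rm an,exp}$ [KUY].
* If $g\in G(\mathbb Q)$ has denominator at most $D$ and $g\mathcal F\cap\mathcal F\ne\emptyset$, then $g$ has height $O(D^n)$ [O2, Theorem 1.1].
* A nonconstant semialgebraic path in $\pi^{-1}(Z)$ has a subarc whose image lies in a positive-dimensional weakly special subvariety of $Z$. This is the Ax–Lindemann theorem [KUY], with [PT, Lemma 4.1].

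Consider the definable family, parametrised by $y\in\mathcal F$,
$$\mathcal Z_y=\{(g,y')\in G(\mathbb R)^+\times\mathcal F:\ y'=gy,\ \pi(y')\in Z\setminus Z^+\}.$$
By Ax–Lindemann, no fibre contains a path whose first coordinate is semialgebraic and whose second coordinate is nonconstant. The Pila–Wilkie theorem, in the form [HP2, Corollary 7.2], then gives for each $\varepsilon>0$ a constant $c_\varepsilon$, **independent of $y$**, such that for all $R\geq1$
$$\#\{y':(g,y')\in\mathcal Z_y\text{ for some rational }g\text{ of height}\le R\}\le c_\varepsilon R^\varepsilon.\tag{3}$$

Apply Proposition 5.4 with $T_0$ to be chosen below. Suppose $s_\gamma\in Z\setminus Z^+$ and $s_\gamma\notin\Phi$. Multiplying $\gamma$ on the left by an element of $\Gamma$, we may assume $y=\gamma x\gamma^{-1}\in\mathcal F$. Let $(T,\Theta)$ satisfy (2).

By (1), the points $[y,\phi_\gamma(u)]$ with $u\in\Theta$ are Galois conjugates of $s_\gamma$. So they lie in $Z\setminus Z^+$. By Lemma 2.2, there are at least $T/3$ of them.

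Each of them equals $\pi(gy)$ for some $g\in G(\mathbb Q)^+\cap K\phi_\gamma(u)^{-1}$ with $gy\in\mathcal F$. By (2), $T^\kappa g\in\operatorname{End}\Lambda_0$, so $g$ has height $O(T^{\kappa n})$.

Taking $\varepsilon=1/(2\kappa n)$ in (3) gives $T/3=O(T^{1/2})$, with a constant independent of $\gamma$ and $T_0$. This is impossible for $T_0$ large. So every $s_\gamma\in Z\setminus Z^+$ lies in $\Phi$. ∎

**Proof of Theorem A.** We use induction on $\dim S$, the case of dimension $0$ being trivial. Let $Z$ be an irreducible component of the Zariski closure of $\Sigma$. We may assume $\dim Z>0$. Since $\Sigma\cap Z$ is dense in $Z$, Proposition 6.1 gives $Z=Z^+$.

A maximal weakly special subvariety of $Z$ is weakly optimal in $Z$. By [DR, Proposition 6.3], these subvarieties come from finitely many families $\pi(\{x_1\}\times X_2)$. Here $(H,X_H)$ is a Shimura subdatum, $H^{\rm ad}=H_1\times H_2$, and $X_H^+=X_1\times X_2$. So for one such family, with $\dim X_2>0$, the members contained in $Z$ are Zariski dense in $Z$.

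At suitable levels we have a finite morphism $\iota:S_H\to S$ and a finite surjective morphism $\psi:S_H\to S_1\times S_2$ of connected Shimura varieties. Consider the images in $S_H$ of those $\{x_1\}\times X_2$ that map into $Z$. Let $Z'$ be an irreducible component of the Zariski closure of their union with $\iota(Z')=Z$. Then $\psi(Z')$ is the closure of a union of fibres $\{s_1\}\times S_2$. So $\psi(Z')=Z_1\times S_2$ for an irreducible $Z_1\subset S_1$.

The set $\iota^{-1}(\Sigma)\cap Z'$ is dense in $Z'$, so its image $\Sigma_1$ is dense in $Z_1$. At each point of $X_H^+$, the Hodge structure $\operatorname{Lie}H_1$ is a subquotient of the Hodge structure $V$. Polarisable Hodge structures are semisimple, so $\Sigma_1$ lies in finitely many isogeny classes.

By induction, $Z_1$ is weakly special. Hence so are $Z_1\times S_2$, the component $Z'$ of its preimage under $\psi$, and $Z=\iota(Z')$. The last assertion of the theorem follows from Lemma 2.1. ∎

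## 7. Proof of Theorem C

We adapt Tate's classical deduction of semisimplicity from finiteness.

**Claim.** *Every parabolic subgroup $Q\subset G_{\mathbb Q_p}$ containing $H$ contains $M_{\mathbb Q_p}$.*

Choose a cocharacter $\lambda$ such that $Q=Q(\lambda)$ consists of the $g$ for which $\lim_{t\to0}\lambda(t)g\lambda(t)^{-1}$ exists. Put $g_i=\lambda(p)^{-i}$ for $i\geq0$.

In a basis of weight vectors for $\lambda$, the map $u\mapsto g_i^{-1}ug_i$ does not increase the entries of $u-1$ for $u\in Q(\mathbb Q_p)$. So some open subgroup $U'\subset U_p$ satisfies $g_i^{-1}U'g_i\subset K_p$ for all $i$. The isogenous points $[x,g_i]\in\mathrm{Sh}_K(G,X)$ are therefore all defined over one finite extension of $F$.

By Theorem B, infinitely many of them coincide. Along a subsequence we thus have $g_i\in Z_G(M)(\mathbb Q)\,g_{i_0}K$. So $\mathrm{Ad}(g_i^{-1})Y$ stays bounded along it for every $Y\in\operatorname{Lie}M$. This means $\operatorname{Lie}M\subset\operatorname{Lie}Q$, which proves the claim.

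*Reductivity.* By the Borel–Tits theorem, there is a parabolic $Q\supset H$ with $R_u(H)\subset R_u(Q)$. By the claim, $M_{\mathbb Q_p}\cap R_u(Q)$ is a normal unipotent subgroup of the reductive group $M_{\mathbb Q_p}$, so it is trivial. It contains $R_u(H)$. Hence $H$ is reductive.

*Centralisers.* The identity component of the centraliser of $H$ is now reductive, so it is generated by its $\mathbb Q_p$-tori. Let $T$ be one of them. It suffices to show that $T$ centralises $M$.

Choose a totally real field $E$ with a completion $E_{\mathfrak p}$ that splits $T$. The diagonal embedding of $G$ in $G'=\operatorname{Res}_{E/\mathbb Q}G_E$ is an embedding of adjoint Shimura data, and it changes neither $M$ nor $H$.

A cocharacter of $T_{E_{\mathfrak p}}$ defines a cocharacter $\lambda$ of $G'_{\mathbb Q_p}$ that centralises $H$. Apply the claim in $G'$ to $Q(\lambda)$ and $Q(-\lambda)$. It shows that $\lambda$ centralises $M$. These cocharacters generate $T_{E_{\mathfrak p}}$, so $T$ centralises $M$. ∎
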